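\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[T1]{fontenc}

\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Defi}[Thm]{Definition}
\newtheorem{Th}{Theorem}
\renewcommand{\theTh}{\Alph{Th}}
\theoremstyle{definition}
\newtheorem{Rmk}[Thm]{Remark}

\newenvironment{enuma}{\begin{enumerate}[{\rm(a)}]\setlength{\itemsep}{6pt}}{\end{enumerate}}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\calp}{\mathcal{P}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\cre}{\operatorname{cr}}
\newcommand{\pcom}{{}^\wedge_p}
\newcommand{\til}{\widetilde}
\newcommand{\lra}{\longrightarrow}
\newcommand{\nsg}{\trianglelefteq}

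\title{Finite groups with prescribed homology in a range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\tableofcontents

A nontrivial finite group has nonzero integral homology in infinitely many
degrees \cite{Sw}. It is much less clear how late the first of these degrees
can be. Call a connected space or a group \emph{$n$-acyclic} if its integral
homology vanishes in degrees $1,\dots,n$. It was once conjectured that every
$3$-acyclic finite group is trivial. Milgram \cite{Mi} disproved this by
showing that the Mathieu group $M_{23}$ is $4$-acyclic; its fifth homology
group is $\Z/7$ (see also \cite{DE}). This left the question, raised in
\cite{Ad} and \cite{Mi}, of whether there is any $n$ for which all $n$-acyclic
finite groups are trivial. We know of no earlier example of a nontrivial finite
group which is $5$-acyclic.

We prove here that there is no such $n$. The result is a special case of the
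answer to a wider question: which homotopy types can be imitated, in a range of
degrees, by finite groups? By the theorem of Kan and Thurston \cite{KT}, every
connected space is the target of a map with acyclic fibre from the classifying
space of a discrete group. If the group is required to be finite, and the fibre
only to be $n$-acyclic, then the only obstruction turns out to be the obvious
one, namely the finiteness of homotopy groups.

A space is called \emph{$\pi$-finite} if it is connected, all of its homotopy
groups are finite, and only finitely many of them are nontrivial.

\begin{Th} \label{ThA}
Let $X$ be a $\pi$-finite space, let $\Lambda$ be a nontrivial finite perfect
group, and fix $n\ge1$. Then there are a finite group $G$ and a map
$f\colon BG\lra X$ whose homotopy fibre is $n$-acyclic. The group $G$ can be
chosen to have a solvable normal subgroup with quotient
$\pi_1(X)\times\Lambda$.
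\end{Th}

The proof of Theorem \ref{ThA} (restated as Theorem \ref{ThmA}) takes the
general aim of realizing a fibration by an extension from the work of Broto, Levi, and Oliver on finite loop spaces
\cite[\S\S\,6--7]{BLO}. They obtain an algebraic model for a space by fibring
it over the classifying space of a finite group, and showing that the fibration
comes from an algebraic extension. To do so, they replace the fibre by a
discrete model, for which twisting functions amount to extension data, and
check that the error made in this replacement is an Eilenberg--Mac\,Lane space
which a finite group cannot detect. Our argument resembles this, although we do not use
their theorems; here the fibre is $K(M,j)$ for a finite $p$-group $M$. After
enlarging the base, we replace $K(M,j)$ by some $K(M',j-1)$. The error is a
space $K(C,j-1)$, and $C$ is chosen so that a product of affine groups in the
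base cannot detect it below a given degree. After $j-1$ such moves, the fibre
is aspherical and the fibration is a group extension.

Each move requires a central subgroup of order prime to $p$, and this creates
homology at other primes. So all of the subgroups which will ever be needed are
placed at the outset in the centre of one perfect group, whose homology is
killed along with everything else. Only finitely many primes have to be
treated, because for large $p$ the subgroups can be taken to be powers of
$\F_p^\times$, and these involve only primes smaller than $p$.

At a single prime, highly acyclic finite groups are classical. Quillen
\cite[\S\,11]{Q} showed that if $q=p^r$, then $\F_q\rtimes\F_q^\times$ and
$GL_m(\F_q)$ have no reduced mod $p$ homology in degrees below $r(p-1)$, and we
use his weight argument. Schur's universal central extension removes $H_2$ from
a perfect group, but in general creates new homology in degree $3$. The
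constructions in \cite{KT} and \cite{BDH} work in all degrees, but they rely on
amalgams and on acyclic groups, and so produce infinite groups. Our vanishing
result, Proposition \ref{p:vanish}, was suggested by the theorems of Betley
\cite{Be} and Suslin \cite[Appendix]{FFSS} on the stable homology of general
linear groups with coefficients in polynomial functors. Its proof is
independent of theirs.

\begin{Th} \label{ThB}
Fix $n\ge2$, finite abelian groups $A_2,\dots,A_n$, and a nontrivial finite
perfect group $\Lambda$. Then there is a finite group $G$, having a solvable
normal subgroup with quotient $\Lambda$, such that
\[ H_1(G;\Z)=0 \qquad\text{and}\qquad H_i(G;\Z)\cong A_i
\quad\text{for $2\le i\le n$.} \]
In particular, there are nontrivial $n$-acyclic finite groups for every $n$.
\end{Th}

\begin{proof}
Let $Y$ be the wedge of the Moore spaces $M(A_i,i)$ for $2\le i\le n$. It is
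simply connected with finite reduced homology groups, so its homotopy groups
are finite by Serre's theorem. Hence its $n$-th Postnikov section $X$ is
$\pi$-finite and simply connected, and $H_i(X;\Z)\cong H_i(Y;\Z)$ for $i\le n$.
Let $f\colon BG\lra X$ be as in Theorem \ref{ThA}. Since the fibre of $f$ is
$n$-acyclic, the Serre spectral sequence shows that $f$ induces isomorphisms in
integral homology in degrees at most $n$. For the last statement, take $A_i=0$
for all $i$, and note that $G$ surjects onto $\Lambda\ne1$.
\end{proof}

The same construction determines the Postnikov sections of plus constructions
and $p$-completions of classifying spaces of finite groups. Such spaces have
finite homotopy groups, which are $p$-groups in the second case
\cite[\S\,VII.4]{BK}. There are no other restrictions.

\begin{Th} \label{ThC}
Fix $n\ge2$, and let $X$ be a connected space such that $\pi_i(X)$ is finite
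for all $i\le n$.
\begin{enuma}
\item There are a finite group $G$ and a perfect subgroup $K\nsg G$ such that
$P_n(BG^+_K)\simeq P_n(X)$.
\item If $\pi_i(X)$ is a $p$-group for each $i\le n$, then
$P_n(BG\pcom)\simeq P_n(X)$ for some group $G=S\rtimes T$, where $S$ is a
finite $p$-group and $T$ is abelian of order prime to $p$.
\end{enuma}
\end{Th}

Thus every $n$-type whose homotopy groups are finite $p$-groups is that of the
classifying space of a $p$-local finite group, and even of one whose Sylow
subgroup is normal.

Section 1 contains the facts we need about acyclic maps and about fibrations
with Eilenberg--Mac\,Lane fibre. The vanishing theorem for affine groups is
proven in Section 2, and is applied in Section 3 to realize fibrations by group
extensions at one prime. The perfect groups which allow us to combine the
primes are constructed in Section 4, and Theorems \ref{ThA} and \ref{ThC} are
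proven in Section 5. Two elementary lemmas on polynomial functors are left to
an appendix.

\textbf{Notation: } Spaces are simplicial sets, and $BG$ is the nerve of $G$.
Fibres of maps are homotopy fibres. We write $P_n(X)$ for the $n$-th Postnikov
section of $X$, $X\pcom$ for its Bousfield--Kan $p$-completion, and $BG^+_K$
for the plus construction with respect to a perfect normal subgroup $K$. All
cochains are normalized.

\bigskip

\section{Background on acyclic maps and twisted fibrations}

Throughout this section, $p$ is a prime and $n\ge1$ is an integer.

\begin{Defi}
A space is \emph{$(p,n)$-acyclic} if it is connected and its homology with
coefficients in $\F_p$ vanishes in degrees $1,\dots,n$. A map between connected
spaces is \emph{$(p,n)$-acyclic} if its fibre is $(p,n)$-acyclic.
\end{Defi}

A homotopy pullback of a $(p,n)$-acyclic map, along a map from a connected
space, is again $(p,n)$-acyclic. So is the map $BG\lra BG'$ induced by a
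surjection whose kernel is finite of order prime to $p$.

\begin{Lem} \label{l:acyclic}
Let $X\xrightarrow{\,f\,}Y\xrightarrow{\,g\,}Z$ be maps between connected
spaces.
\begin{enuma}
\item If $f$ and $g$ are $(p,n)$-acyclic, then so is $gf$.
\item Assume that $gf$ is $(p,n)$-acyclic, and that the fibre of $g$ is simply
connected and has the mod $p$ homology of a point. Then $f$ is $(p,n)$-acyclic.
\item If $Y$ is simply connected and $H_i(Y,X;\F_p)=0$ for $i\le n+1$, then $f$
is $(p,n)$-acyclic.
\end{enuma}
\end{Lem}

\begin{proof}
The three fibres form a fibration sequence $F_f\lra F_{gf}\lra F_g$, with Serre
spectral sequence $E^2_{s,t}=H_s(F_g;H_t(F_f;\F_p))$. In case (a),
$E^2_{s,t}=0$ for $0<s+t\le n$. In case (b), the coefficients are constant and
$E^2_{s,t}=0$ for $s>0$, so $H_*(F_f;\F_p)\cong H_*(F_{gf};\F_p)$.

In case (c), $F_f$ is connected, and there is a spectral sequence
\[ H_s\bigl(Y;\til H_t(F_f;\F_p)\bigr)\Longrightarrow H_{s+t+1}(Y,X;\F_p) \]
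with constant coefficients. If $t$ is minimal such that
$\til H_t(F_f;\F_p)\ne0$, then $H_{t+1}(Y,X;\F_p)\ne0$, and hence $t>n$.
\end{proof}

We use the following explicit model for twisted cartesian products with
Eilenberg--Mac\,Lane fibre. Recall that $K(M,j)$ can be taken to be the
simplicial abelian group $Z^j(\Delta^\bullet;M)$ of cocycles on the standard
simplices, and that the simplicial abelian group $C^j(\Delta^\bullet;M)$ is
contractible \cite[\S\,23]{Ma}.

\begin{Defi} \label{d:E}
Let $M$ be a local system of abelian groups on a space $B$, and fix $j\ge1$ and
a cocycle $\kappa\in Z^{j+1}(B;M)$. Let $E(\kappa)$ be the simplicial set whose
$m$-simplices are the pairs $(\sigma,c)$ such that
\[ \sigma\colon\Delta^m\lra B,\qquad c\in C^j(\Delta^m;\sigma^*M),
\qquad \delta c=\sigma^*\kappa. \]
\end{Defi}

The projection $E(\kappa)\lra B$ is a fibre bundle with fibre $K(M,j)$, and
hence is a Kan fibration. The fundamental group of $B$ acts on the homology of
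the fibre through its action on $M$. The construction commutes with pullback
along maps to $B$. Conversely, the theory of twisted $k$-invariants (\cite{Ro}
or \cite[\S\,VI.5]{GJ}) gives the following.

\begin{Prop} \label{p:kinv}
Let $E\lra B$ be a fibration over a connected space whose fibre is a $K(M,j)$
with $j\ge2$. Regard $M$ as a local system on $B$ via the monodromy. Then $E$
is equivalent over $B$ to $E(\kappa)$ for some $\kappa\in Z^{j+1}(B;M)$.
\end{Prop}

When $j=1$ and $B=BG$, the homotopy exact sequence shows that $E(\kappa)$ is
the classifying space of a group which surjects onto $G$ with kernel $M$. The
next lemma, a geometric form of dimension shifting, is our means of reducing to
that case.

\begin{Lem} \label{l:shift}
Let $0\to M\to C\to M'\to0$ be an exact sequence of $G$-modules, and fix
$j\ge2$. Assume that $\kappa\in Z^{j+1}(BG;M)$ represents zero in
$H^{j+1}(G;C)$. Then there are cocycles
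\[ \kappa'\in Z^j(BG;M') \qquad\text{and}\qquad
\lambda\in Z^j(E(\kappa);C), \]
and a weak equivalence $E(\lambda)\lra E(\kappa')$ over $BG$.
\end{Lem}

\begin{proof}
Choose $b\in C^j(BG;C)$ such that $\delta b=\kappa$, and let $\kappa'$ be its
image in $C^j(BG;M')$. This is a cocycle, since $\delta b$ takes values in $M$.
There is a tautological $M$-valued $j$-cochain on $E(\kappa)$, whose pullback
to a simplex $(\sigma,c)$ is $c$, and whose coboundary is the pullback of
$\kappa$. Let $\lambda$ be the pullback of $b$ minus this cochain. Then
$\lambda$ is a cocycle.

An $m$-simplex of $E(\lambda)$ is a triple $(\sigma,c,a)$, where $(\sigma,c)$
is an $m$-simplex of $E(\kappa)$, $a\in C^{j-1}(\Delta^m;\sigma^*C)$, and
$\delta a=\sigma^*b-c$. This last equation determines $c$, and implies that
$\delta c=\sigma^*\kappa$. So we can identify the simplices of $E(\lambda)$
with the pairs $(\sigma,a)$ such that $\sigma^*b-\delta a$ takes values in $M$.
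Reduction of $a$ modulo $M$ now defines a map $E(\lambda)\lra E(\kappa')$
between fibrations over $BG$. On the fibres over the base point, it is the
surjection of simplicial abelian groups
\[ \bigl\{a\in C^{j-1}(\Delta^\bullet;C)\,\big|\,
\delta a\in C^j(\Delta^\bullet;M)\bigr\}
\lra Z^{j-1}(\Delta^\bullet;M'). \]
Its kernel $C^{j-1}(\Delta^\bullet;M)$ is contractible, so the map is a weak
equivalence.
\end{proof}

\bigskip

\section{A vanishing theorem for affine groups}

In this section and the next, we fix a prime $p$, an integer $n\ge2$, and a
power $q=p^r$ such that
\begin{equation} \label{e:q}
r(p-1)>n.
\end{equation}
Let $R=\Z/p^k$ for some $k\ge1$. Tensor products of $R$-modules are taken over
$R$.

\begin{Defi} \label{d:affine}
Set $T=\F_q^\times$. An $R[T]$-module $V$ is \emph{standard} if it is nonzero,
finitely generated and free over $R$, and $V/pV$ is a direct sum of copies of
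$\F_q$ with $T$ acting by multiplication. For such $V$, set
\[ V^+=R\oplus V,\qquad U(V)=\Hom_R(V,R),\qquad H(V)=U(V)\rtimes T. \]
The group $H(V)$ acts on $V^+$ by the formulas
\[ u\cdot(a,v)=(a+u(v),v) \qquad\text{and}\qquad t\cdot(a,v)=(a,tv) \]
for $u\in U(V)$ and $t\in T$. We write $e=(1,0)\in V^+$.
\end{Defi}

The vector $e$ is fixed by $H(V)$, and this allows us to embed any $R$-module
$I$ equivariantly in $I\otimes V^+$. On the other hand, we will see that $V^+$
and its tensor powers have no coinvariants in the relevant range. We begin with
Quillen's weight argument \cite[\S\,11]{Q}.

\begin{Lem} \label{l:weights}
Let $V$ be standard. Then for $1\le i\le n$, neither $(V/pV)^{\otimes i}$ nor
its dual has any nonzero $T$-coinvariants.
\end{Lem}

\begin{proof}
After extending scalars to $\F_q$, the module $V/pV$ becomes a sum of
characters $t\mapsto t^{p^s}$ with $0\le s<r$. So its $i$-th tensor power
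becomes a sum of characters $t\mapsto t^w$, where $w=\sum_{s=0}^{r-1}a_sp^s$,
$a_s\ge0$, and $\sum a_s=i$. We must show that $q-1$ does not divide any such
$w$.

Among all nonzero sequences $(a_s)$ of nonnegative integers for which $q-1$
divides $\sum a_sp^s$, choose one with $\sum a_s$ minimal. If $a_s\ge p$ for
some $s$, we could subtract $p$ from $a_s$ and add $1$ to $a_{s+1}$ (indices
modulo $r$), contradicting minimality. Hence $a_s\le p-1$ for all $s$, and
$0<\sum a_sp^s\le q-1$. So equality holds, $a_s=p-1$ for all $s$, and
$\sum a_s=r(p-1)>n$ by \eqref{e:q}.
\end{proof}

By a \emph{functor of degree at most $n$}, we mean a functor $F$ from finitely
generated free $R$-modules to $\F_p$-vector spaces such that $F(0)=0$, and
whose $(n+1)$-st cross effect vanishes. The definition of cross effects is
recalled in the appendix.

\begin{Lem} \label{l:H0}
Let $V$ be standard, and set $H=H(V)$.
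\begin{enuma}
\item The space $BH$ is $(p,n)$-acyclic.
\item For each functor $F$ of degree at most $n$, $H_0(H;F(V^+))=0$.
\end{enuma}
\end{Lem}

\begin{proof}
\textbf{(a) } Set $U=U(V)$. Since $|T|$ is prime to $p$, we have
$H_i(H;\F_p)\cong H_0(T;H_i(U;\F_p))$. For $1\le i\le n$, the functor
$H_i(-;\F_p)$ has degree at most $n$ by Lemma \ref{l:poly}(a). Also, $U$ is
free over $R$, and $U/pU$ is dual to $V/pV$. So $H_0(T;H_i(U;\F_p))=0$ by
Lemmas \ref{l:weights} and \ref{l:coinv}.

\smallskip

\noindent\textbf{(b) } By Lemma \ref{l:coinv}, it suffices to show that
$(V^+/pV^+)^{\otimes i}$ has no nonzero $H$-coinvariants for $1\le i\le n$. As
a $T$-module, it is the direct sum of the line spanned by $e^{\otimes i}$ and
of copies of $(V/pV)^{\otimes l}$ for $1\le l\le i$. So by Lemma
\ref{l:weights}, its $H$-coinvariants are spanned by the class of
$e^{\otimes i}$. Choose $u\in U$ and $v\in V$ such that $u(v)=1$. Then
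\[ (u-1)\cdot\bigl(v\otimes e^{\otimes(i-1)}\bigr)=e^{\otimes i}, \]
and so this class is zero.
\end{proof}

Lemma \ref{l:H0}(b) gives vanishing only in degree zero. By taking tensor
products, we can extend this to as many degrees as we wish without losing the
fixed vector.

\begin{Prop} \label{p:vanish}
Let $V_1,\dots,V_m$ be standard, where $m\ge1$, and let
\[ H=H(V_1)\times\dots\times H(V_m) \qquad\text{act on}\qquad
W=V_1^+\otimes\dots\otimes V_m^+ \]
factor by factor. Then $H_s(H;F(W))=0$ for each $s<m$ and each functor $F$ of
degree at most $n$.
\end{Prop}

\begin{proof}
We argue by induction on $m$, the case $m=1$ being Lemma \ref{l:H0}(b). Assume
$m>1$, and write $H=H'\times H(V_m)$ and $W=W'\otimes V_m^+$. For $b\ge0$,
define a functor $F_b$ by setting
\[ F_b(L)=H_b\bigl(H(V_m);F(L\otimes V_m^+)\bigr) \]
for each finitely generated free $R$-module $L$. By Lemma \ref{l:poly}(b),
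$F_b$ has degree at most $n$, and so does $F(L\otimes-)$ for each $L$. Lemma
\ref{l:H0}(b), applied to $F(L\otimes-)$, shows that $F_0=0$.

Consider the Lyndon--Hochschild--Serre spectral sequence
\[ E^2_{a,b}=H_a\bigl(H';F_b(W')\bigr)\Longrightarrow H_{a+b}(H;F(W)). \]
We have just seen that $E^2_{a,0}=0$ for all $a$. By the induction hypothesis,
$E^2_{a,b}=0$ for $a<m-1$. So $E^2_{a,b}=0$ whenever $a+b<m$.
\end{proof}

\bigskip

\section{Extensions which realize fibrations}

We keep the numbers $p$, $n$, and $q$ of the last section. The following lemma
lowers by one the dimension of an Eilenberg--Mac\,Lane fibre.

\begin{Lem} \label{l:step}
Let $G$ be a finite group, and let $M$ be a finite $G$-module of $p$-power
order. Fix $j\ge2$ and $\kappa\in Z^{j+1}(BG;M)$. Let $G'\lra G$ be a central
extension with kernel $(\F_q^\times)^{n+1}$. Then there are
\begin{itemize}
\item a surjection $G''\lra G'$ whose kernel is a finite $p$-group;
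\item a finite $G''$-module $M'$ of $p$-power order, and a cocycle
$\kappa'\in Z^j(BG'';M')$; and
\item a $(p,n)$-acyclic map $E(\kappa')\lra E(\kappa)$ which covers
$BG''\lra BG$ up to homotopy.
\end{itemize}
\end{Lem}

\begin{proof}
Write the kernel of $G'\lra G$ as $T'=T_0\times\dots\times T_n$, where
$T_\alpha=\F_q^\times$ for each $\alpha$. Choose $k\ge1$ such that $p^kM=0$,
and set $R=\Z/p^k$.

\smallskip

\noindent\textbf{Step 1: } We first construct $G''$. Let $\calo$ be the ring of
integers in the unramified extension of $\Q_p$ with residue field $\F_q$, and
identify $\F_q^\times$ with the group of $(q-1)$-st roots of unity in $\calo$.
Let $\calo_\alpha$ denote $\calo/p^k\calo$, with $T'$ acting by multiplication
via its projection to $T_\alpha$. Set
\[ V_\alpha=R[G']\otimes_{R[T']}\calo_\alpha. \]
Since $T'$ is central in $G'$, the restriction of $V_\alpha$ to $T'$ is a
direct sum of copies of $\calo_\alpha$. Thus $V_\alpha$ is a standard
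$R[T_\alpha]$-module, and $T_\beta$ acts trivially on it for $\beta\ne\alpha$.

The group $G'$ acts on each of the finite $p$-groups $U(V_\alpha)$, and we set
\[ G''=\bigl(U(V_0)\times\dots\times U(V_n)\bigr)\rtimes G'. \]
The kernel of $G''\lra G$ is then
\[ H=H(V_0)\times\dots\times H(V_n). \]
Each $V_\alpha^+=R\oplus V_\alpha$ is a $G''$-module, where $G'$ acts trivially
on $R$ and in the given way on $V_\alpha$, $U(V_\alpha)$ acts as in Definition
\ref{d:affine}, and $U(V_\beta)$ acts trivially for $\beta\ne\alpha$. The
vector $e\in V_\alpha^+$ is fixed by $G''$.

\smallskip

\noindent\textbf{Step 2: } Let $I=\Map(G,M)$ be the coinduced $G$-module, with
its natural embedding $M\subseteq I$. Regard $M$ and $I$ as $G''$-modules by
inflation, and set
\[ W=V_0^+\otimes\dots\otimes V_n^+ \qquad\text{and}\qquad C=I\otimes W. \]
The map $x\mapsto x\otimes e\otimes\dots\otimes e$ from $I$ to $C$ is
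$G''$-equivariant, and is split injective as a map of $R$-modules. We use it to
regard $M$ as a submodule of $C$, and set $M'=C/M$.

Let $\kappa''\in Z^{j+1}(BG'';M)$ be the pullback of $\kappa$. Since
$H^{j+1}(G;I)=0$, it represents zero in $H^{j+1}(G'';C)$. So by Lemma
\ref{l:shift}, there are cocycles $\kappa'\in Z^j(BG'';M')$ and
$\lambda\in Z^j(E(\kappa'');C)$, and maps
\[ E(\kappa')\xleftarrow{\ \simeq\ }E(\lambda)\lra E(\kappa'')\lra E(\kappa), \]
where the first two are maps over $BG''$ and the third covers $BG''\lra BG$.

\smallskip

\noindent\textbf{Step 3: } It remains to show that the fibre $\Phi$ of
$E(\lambda)\lra E(\kappa)$ is $(p,n)$-acyclic. Since $E(\kappa'')$ is the
pullback of $E(\kappa)$ to $BG''$, the fibre of $E(\kappa'')\lra E(\kappa)$ is
$BH$. Hence there is a fibration sequence
\[ K(C,j-1)\lra\Phi\lra BH, \]
in which $H$ acts on the homology of the fibre through its action on $C$. In
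particular, $\Phi$ is connected, since $j\ge2$.

Now $H$ acts trivially on $I$. So for $t\ge1$, the $H$-module
$H_t(K(C,j-1);\F_p)$ is equal to $F_t(W)$, where
\[ F_t(L)=H_t\bigl(K(I\otimes L,j-1);\F_p\bigr). \]
By Lemma \ref{l:poly}(a), $F_t$ has degree at most $t$. Proposition
\ref{p:vanish}, applied with $m=n+1$, now shows that in the Serre spectral
sequence for $H_*(\Phi;\F_p)$,
\[ E^2_{s,t}=H_s(H;F_t(W))=0 \qquad\text{for $1\le t\le n$ and $s\le n$.} \]
Also, $E^2_{s,0}=H_s(H;\F_p)=0$ for $1\le s\le n$, by Lemma \ref{l:H0}(a) and
the K\"unneth formula. Thus $E^2_{s,t}=0$ whenever $0<s+t\le n$.
\end{proof}

We can now climb a Postnikov tower. It will be important that the number of
copies of $\F_q^\times$ used in doing so depends only on $n$, and not on the
groups or the spaces involved. Set
\[ \nu=n(n-1)/2. \]

\begin{Prop} \label{p:realize}
Let $\Gamma$ be a finite group with a central subgroup
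$T\cong(\F_q^\times)^{\nu(n+1)}$. Let $Y\lra B(\Gamma/T)$ be a map whose fibre
is connected, and has homotopy groups which are finite $p$-groups and vanish
above degree $n$. Then there are a surjection $G\lra\Gamma$ whose kernel is a
finite $p$-group, and a $(p,n)$-acyclic map $BG\lra Y$ whose composite to
$B(\Gamma/T)$ is homotopic to the map induced by $G\lra\Gamma/T$.
\end{Prop}

\begin{proof}
Write $T=T^{(1)}\times\dots\times T^{(\nu)}$, where each factor is isomorphic
to $(\F_q^\times)^{n+1}$. For $0\le i\le\nu$, set
\[ \Gamma_i=\Gamma\big/\bigl(T^{(i+1)}\cdots T^{(\nu)}\bigr), \]
so that $\Gamma_0=\Gamma/T$ and $\Gamma_\nu=\Gamma$. Say that a group
\emph{lies over} $\Gamma_i$ if it is equipped with a surjection onto $\Gamma_i$
whose kernel is a finite $p$-group.

If $G$ lies over $\Gamma_i$ and $i<\nu$, then
$G'=G\times_{\Gamma_i}\Gamma_{i+1}$ is a central extension of $G$ with kernel
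$(\F_q^\times)^{n+1}$, and it lies over $\Gamma_{i+1}$. When Lemma
\ref{l:step} is applied to this extension, the resulting group $G''$ also lies
over $\Gamma_{i+1}$, compatibly with the maps to $\Gamma_0$.

Let
\[ Y\simeq Y_n\lra Y_{n-1}\lra\cdots\lra Y_1\lra B\Gamma_0 \]
be the Moore--Postnikov factorization of the given map. We construct, for
$1\le j\le n$, a group $G_j$ lying over $\Gamma_{j(j-1)/2}$, and a
$(p,n)$-acyclic map $BG_j\lra Y_j$ which commutes up to homotopy with the maps
to $B\Gamma_0$. The proposition is the case $j=n$.

The fibre of $Y_1\lra B\Gamma_0$ is the classifying space of a finite
$p$-group. So $Y_1\simeq BG_1$, where $G_1=\pi_1(Y_1)$ lies over $\Gamma_0$.

Now assume that $2\le j\le n$, and that $G_{j-1}$ has been constructed. The
fibre of $Y_j\lra Y_{j-1}$ is $K(M,j)$ for some finite abelian $p$-group $M$.
By Proposition \ref{p:kinv}, the pullback of this fibration to $BG_{j-1}$ is
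equivalent to $E(\kappa)$ for some $\kappa\in Z^{j+1}(BG_{j-1};M)$. The map
$E(\kappa)\lra Y_j$ is a pullback of $BG_{j-1}\lra Y_{j-1}$, and hence is
$(p,n)$-acyclic.

Apply Lemma \ref{l:step} $j-1$ times in succession, each time with the central
extension described above. Since
\[ \tfrac12(j-1)(j-2)+(j-1)=\tfrac12\,j(j-1), \]
we obtain a group $G^*$ lying over $\Gamma_{j(j-1)/2}$, a finite $G^*$-module
$M^*$ of $p$-power order, a cocycle $\kappa^*\in Z^2(BG^*;M^*)$, and a map
$E(\kappa^*)\lra E(\kappa)$ which covers $BG^*\lra BG_{j-1}$ up to homotopy.
This map is $(p,n)$-acyclic by Lemma \ref{l:acyclic}(a). The fibre of
$E(\kappa^*)\lra BG^*$ is $K(M^*,1)$, so $E(\kappa^*)\simeq BG_j$ for a group
$G_j$ which surjects onto $G^*$ with kernel $M^*$. Then $G_j$ lies over
$\Gamma_{j(j-1)/2}$, and the composite $BG_j\lra E(\kappa)\lra Y_j$ has the
required properties.
\end{proof}

\bigskip

\section{Perfect groups with large centre}

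To apply Proposition \ref{p:realize} at several primes at once, we need a group
whose centre is large. It has to be perfect, since passing to an extension
never makes $H_1$ smaller, and we must keep control of the primes dividing its
order.

\begin{Lem} \label{l:perfect}
Let $\Lambda$ be a nontrivial finite perfect group, and let $Z$ be a finite
abelian group. Then there is a finite perfect group $\Sigma=N\rtimes\Lambda$
such that $N$ is nilpotent of class at most two, $N$ contains a copy of $Z$
which is central in $\Sigma$, and every prime dividing $|N|$ divides $|Z|$.
\end{Lem}

\begin{proof}
Assume first that $Z=\Z/m$. Let $J$ be the augmentation ideal in
$(\Z/m)[\Lambda]$. Let $\langle-,-\rangle$ be the $\Lambda$-invariant bilinear
form on $(\Z/m)[\Lambda]$ for which the group elements are an orthonormal
basis. Set $N=J\times J\times Z$, with multiplication
\[ (x,y,z)\cdot(x',y',z')=\bigl(x+x',\,y+y',\,z+z'+\langle x,y'\rangle\bigr), \]
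and let $\Lambda$ act on $N$ by $g(x,y,z)=(gx,gy,z)$. Then $Z$ is central in
$N\rtimes\Lambda$, and $N/Z\cong J\times J$ is abelian.

The commutator of $(x,0,0)$ and $(0,y,0)$ is $(0,0,\langle x,y\rangle)$. If $g$
and $h$ are distinct nonidentity elements of $\Lambda$, then
$\langle g-1,h-1\rangle=1$. Hence $Z=[N,N]$. Furthermore,
\[ H_0(\Lambda;J)\cong H_1(\Lambda;\Z/m)=0 \]
since $\Lambda$ is perfect. So $H_0(\Lambda;N/[N,N])=0$, and $N\rtimes\Lambda$
is perfect.

In general, write $Z$ as a product of cyclic groups, and let $N$ be the product
of the groups just constructed, with the diagonal action of $\Lambda$. Then
again $H_0(\Lambda;N/[N,N])=0$.
\end{proof}

The homology of a perfect group can be killed by a fibration of the type
considered in Proposition \ref{p:realize}.

\begin{Lem} \label{l:cover}
Let $\Sigma$ be a finite perfect group. Then for each prime $p$ and each
$n\ge1$, there are a $(p,n)$-acyclic space $A$ and a map $A\lra B\Sigma$ whose
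fibre is connected, and has homotopy groups which are finite $p$-groups and
vanish above degree $n$.
\end{Lem}

\begin{proof}
The plus construction $B\Sigma^+_\Sigma$ is simply connected with finite
reduced homology groups, so its homotopy groups are finite. Let $Q$ be the
$(n+1)$-st Postnikov section of its localization at $p$. Then $Q$ is simply
connected, its homotopy groups are finite $p$-groups, and
$H_i(Q,B\Sigma;\F_p)=0$ for $i\le n+2$. The fibre $A$ of $B\Sigma\lra Q$ is
$(p,n)$-acyclic by Lemma \ref{l:acyclic}(c). The fibre of $A\lra B\Sigma$ is
$\Omega Q$, which is as required.
\end{proof}

\bigskip

\section{The proofs of Theorems A and C}

The version of Theorem \ref{ThA} which we prove gives some extra information
about the solvable normal subgroup.

\begin{Thm} \label{ThmA}
Let $X$ be a $\pi$-finite space, and set $\pi=\pi_1(X)$. Let $\Lambda$ be a
nontrivial finite perfect group, and fix $n\ge1$. Then there are a finite group
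$G$, a map $f\colon BG\lra X$ with $n$-acyclic fibre, and normal subgroups
$N_1\le N_2$ of $G$, such that $N_1$ is nilpotent, $N_2/N_1$ is nilpotent of
class at most two, and $G/N_2\cong\pi\times\Lambda$.
\end{Thm}

\begin{proof}
After increasing $n$ if necessary, we can assume that $n\ge2$, and that
$\pi_i(X)=0$ for $i>n$. Set $\nu=n(n-1)/2$ as before.

\smallskip

\noindent\textbf{Step 1: } We first choose a finite set of primes. For each
prime $p$, let $q_p=p^r$, where $r$ is the least integer such that $r(p-1)>n$.
Thus $q_p=p$ for all $p>n+1$. Choose an integer $\beta$ which is at least as
large as
\begin{itemize}
\item $q_p$, for each of the finitely many primes $p\le n+1$; and
\item each prime which divides $|\Lambda|$, or divides $|\pi_i(X)|$ for some
$i\ge2$.
\end{itemize}
Let $\Pi$ be the set of primes $p\le\beta$. For each $p\in\Pi$, we have
$q_p\le\beta$, and hence every prime dividing $q_p-1$ also lies in $\Pi$.

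Set $T_p=(\F_{q_p}^\times)^{\nu(n+1)}$ for $p\in\Pi$. Let
$\Sigma=N\rtimes\Lambda$ be the perfect group given by Lemma \ref{l:perfect}
when $Z=\prod_{p\in\Pi}T_p$. Every prime dividing $|\Sigma|$ lies in $\Pi$. Set
$\Gamma=\pi\times\Sigma$; then each $T_p$ is a central subgroup of $\Gamma$.

\smallskip

\noindent\textbf{Step 2: } The universal cover $\til X$ of $X$ is simply
connected and $\pi$-finite, and so it is equivalent to the product of its
localizations $\til X_{(p)}$. These are contractible for $p\notin\Pi$. For
$p\in\Pi$, let $X_p\lra B\pi$ be the fibrewise localization at $p$ of
$X\lra B\pi$: a fibration with fibre $\til X_{(p)}$ (see \cite[\S\,I.8]{BK}).
The map from $X$ to the fibre product of the $X_p$ over $B\pi$ is an
equivalence on fibres, and we identify $X$ with this fibre product. For
$p\notin\Pi$, set $X_p=B\pi$.

For every prime $p$, the fibre of the projection $X\lra X_p$ is the product of
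the $\til X_{(\ell)}$ for $\ell\ne p$. It is thus simply connected, and has the
mod $p$ homology of a point.

\smallskip

\noindent\textbf{Step 3: } Fix $p\in\Pi$. Since $\Sigma/T_p$ is perfect, Lemma
\ref{l:cover} provides a map $A_p\lra B(\Sigma/T_p)$, where $A_p$ is
$(p,n)$-acyclic. The map
\[ X_p\times A_p\lra B\pi\times B(\Sigma/T_p)=B(\Gamma/T_p) \]
satisfies the hypotheses of Proposition \ref{p:realize}, with $q=q_p$ and
$T=T_p$. So there are a surjection $G_p\lra\Gamma$ whose kernel $K_p$ is a
finite $p$-group, and a $(p,n)$-acyclic map $BG_p\lra X_p\times A_p$ which
commutes up to homotopy with the maps to $B(\Gamma/T_p)$. Upon composing with
the projection to $X_p$, whose fibre is $A_p$, we get a map
\[ f_p\colon BG_p\lra X_p, \]
which is $(p,n)$-acyclic by Lemma \ref{l:acyclic}(a). Since $X_p\lra B\pi$ is a
fibration, we can change $f_p$ by a homotopy so that it commutes strictly with
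the maps to $B\pi$.

\smallskip

\noindent\textbf{Step 4: } Let $G$ be the fibre product over $\Gamma$ of the
groups $G_p$ for $p\in\Pi$. The kernel of $G\lra\Gamma$ is the nilpotent group
$N_1=\prod_{p\in\Pi}K_p$. Let $N_2\le G$ be the inverse image of
$N\le\Gamma$. Then $N_2/N_1\cong N$ and $G/N_2\cong\pi\times\Lambda$.

The composites $BG\lra BG_p\xrightarrow{f_p}X_p$ all cover the same map to
$B\pi$, and hence together define a map $f\colon BG\lra X$. We claim that for
every prime $p$, the composite
\begin{equation} \label{e:comp}
BG\xrightarrow{\ f\ }X\lra X_p
\end{equation}
is $(p,n)$-acyclic. If $p\in\Pi$, this holds because $f_p$ is $(p,n)$-acyclic,
and $G\lra G_p$ is surjective with kernel of order prime to $p$. If
$p\notin\Pi$, then \eqref{e:comp} is induced by the surjection $G\lra\pi$,
whose kernel has order $|N_1|\cdot|\Sigma|$, and this is prime to $p$ by
Step 1.

By Step 2 and Lemma \ref{l:acyclic}(b), the fibre $\Phi$ of $f$ is
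$(p,n)$-acyclic for every prime $p$. In particular it is connected, and
$H_i(\Phi;\Z)\otimes\F_p=0$ for all $p$ and all $1\le i\le n$. The homotopy
groups of $\Phi$ are finite, so its integral homology groups are finitely
generated. Hence $\Phi$ is $n$-acyclic.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{ThC}}]
We can replace $X$ by $P_n(X)$, and thus assume that $X$ is $\pi$-finite with
no homotopy above degree $n$. Set $\pi=\pi_1(X)$, and let $\til X$ be the
universal cover.

\smallskip

\noindent\textbf{(a) } Let $f\colon BG\lra X$ be as in Theorem \ref{ThmA}, for
any choice of $\Lambda$. Let $\Phi$ be its fibre, and let $K$ be the kernel of
the surjection $G\lra\pi$ which it induces. Then $\Phi$ is also the fibre of
the map $BK\lra\til X$ which covers $f$. So $K$ is a quotient of $\pi_1(\Phi)$,
and hence is perfect. Thus $f$ factors through a map $BG^+_K\lra X$ which is an
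isomorphism on fundamental groups. The induced map $BK^+_K\lra\til X$ of
universal covers is an isomorphism in integral homology in degrees at most $n$,
and is surjective in degree $n+1$. By Whitehead's theorem, it is an isomorphism
on $\pi_i$ for $i\le n$.

\smallskip

\noindent\textbf{(b) } Choose $q$ as in \eqref{e:q}, and set
$T=(\F_q^\times)^{\nu(n+1)}$. Apply Proposition \ref{p:realize} to
$\Gamma=\pi\times T$ and the map $X\lra B\pi$. We get a $(p,n)$-acyclic map
$f\colon BG\lra X$, where $G$ has a normal $p$-subgroup $S$ with quotient $T$.
By the Schur--Zassenhaus theorem, $G\cong S\rtimes T$.

Let $K=\Ker[G\lra\pi]$. As in (a), $K$ is a quotient of the fundamental group
of the fibre of $f$, so $H_1(K;\F_p)=0$. Hence $BK\pcom$ is simply connected,
has the mod $p$ homology of $BK$, and has finite $p$-groups as homotopy groups
\cite[\S\S\,VII.3--4]{BK}. Since $\pi$ is a finite $p$-group, $BK\pcom$ is the
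universal cover of $BG\pcom$, with covering group $\pi$
\cite[\S\,II.5]{BK}. Also, $X$ is nilpotent with finite $p$-groups as homotopy
groups, and hence is $p$-complete. So $f$ induces a map $BG\pcom\lra X$ which
is an isomorphism on fundamental groups.

For the induced map of universal covers, $H_i(\til X,BK\pcom;\F_p)=0$ for
$i\le n+1$, since $BK\lra\til X$ is $(p,n)$-acyclic. The corresponding integral
homology groups are finite $p$-groups, so they also vanish for $i\le n+1$.
Whitehead's theorem again gives an isomorphism on $\pi_i$ for $i\le n$.
\end{proof}

\begin{Rmk}
The factor $\Lambda$ in Theorem \ref{ThA} cannot be omitted, since a solvable
group with $H_1=0$ is trivial. Any choice of $\Lambda$ will do, so there are
$n$-acyclic finite groups with just one nonabelian composition factor,
isomorphic to the alternating group on five letters. The groups we construct
are extremely large, and the method says nothing about how acyclic a finite
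\emph{simple} group can be.
\end{Rmk}

\bigskip

\appendix

\section{Polynomial functors}

Set $R=\Z/p^k$, and let $\calp$ be the category of finitely generated free
$R$-modules. All functors considered here go from $\calp$ to $\F_p$-vector
spaces, and send $0$ to $0$. The material in this appendix is standard, and
goes back to Eilenberg and Mac\,Lane \cite[\S\,9]{EM}.

Let $W=W_1\oplus\dots\oplus W_d$ in $\calp$. For
$J\subseteq\{1,\dots,d\}$, let $e_J\colon W\lra W$ be the projection onto the
sum of the $W_i$ for $i\in J$. The \emph{$d$-th cross effect}
$\cre_dF(W_1,\dots,W_d)$ of a functor $F$ is the image of the idempotent
\begin{equation} \label{e:idem}
\sum_{J}(-1)^{d-|J|}F(e_J)\colon F(W)\lra F(W).
\end{equation}
It is functorial in each $W_i$, and $\cre_1F=F$. We say that $F$ has
\emph{degree at most $d$} if $\cre_{d+1}F=0$; the higher cross effects then
also vanish. The cross effect $\cre_{d+1}F$ measures the failure of $\cre_dF$
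to be additive in any one of its variables. So if $F$ has degree at most $d$,
then $\cre_dF$ is additive in each variable, and there is a natural isomorphism
\begin{equation} \label{e:multi}
\cre_dF(W_1,\dots,W_d)\cong
\cre_dF(R,\dots,R)\otimes(W_1/pW_1)\otimes\dots\otimes(W_d/pW_d).
\end{equation}

\begin{Lem} \label{l:poly}
\begin{enuma}
\item For each $R$-module $I$ and each $j,t\ge1$, the functor
$W\mapsto H_t(K(I\otimes W,j);\F_p)$ has degree at most $t$.
\item Assume that $F$ has degree at most $d$, and that a group $H$ acts
$R$-linearly on an object $L$ of $\calp$. Then for each $b\ge0$, the functor
$W\mapsto H_b(H;F(W\otimes L))$ has degree at most $d$. In particular (taking
$H=1$), so does $W\mapsto F(W\otimes L)$.
\end{enuma}
\end{Lem}

\begin{proof}
\textbf{(a) } The functor vanishes on $0$ since $t\ge1$. By the K\"unneth
formula, its value on $W_1\oplus\dots\oplus W_d$ is
\[ \bigoplus_{t_1+\dots+t_d=t}\ \bigotimes_{i=1}^d
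H_{t_i}\bigl(K(I\otimes W_i,j);\F_p\bigr). \]
Since the spaces are connected, $e_J$ induces the projection onto those
summands for which $t_i=0$ for all $i\notin J$. So \eqref{e:idem} is the
projection onto the summands for which all $t_i$ are positive, and there are
none if $d>t$.

\smallskip

\noindent\textbf{(b) } The idempotent which defines the $(d+1)$-st cross effect
of this functor at $(W_1,\dots,W_{d+1})$ is obtained by applying the additive
functor $H_b(H;-)$ to the idempotent which defines
$\cre_{d+1}F(W_1\otimes L,\dots,W_{d+1}\otimes L)$. The latter is zero.
\end{proof}

\begin{Lem} \label{l:coinv}
Let a group $H$ act $R$-linearly on an object $L$ of $\calp$. Assume that
$H_0(H;(L/pL)^{\otimes i})=0$ for all $1\le i\le d$. Then $H_0(H;F(L))=0$ for
each functor $F$ of degree at most $d$.
\end{Lem}

\begin{proof}
We use induction on $d$. If $d=0$, then $F=0$. Otherwise, consider the natural
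transformation
\[ \varphi_W\colon\cre_dF(W,\dots,W)\subseteq F(W^{\oplus d})
\xrightarrow{\ F(\mathrm{sum})\ }F(W), \]
and let $F'$ be its cokernel. If $W=W_1\oplus\dots\oplus W_d$, with inclusions
$\iota_i\colon W_i\lra W$, then the inclusion of $\cre_dF(W_1,\dots,W_d)$ in
$F(W)$ is equal to $\varphi_W\circ\cre_dF(\iota_1,\dots,\iota_d)$. So the image
of \eqref{e:idem} lies in the image of $\varphi_W$, and hence $\cre_dF'=0$.
Thus $F'$ has degree at most $d-1$, and $H_0(H;F'(L))=0$ by induction.

By \eqref{e:multi}, the source of $\varphi_L$ is a direct sum of copies of the
$H$-module $(L/pL)^{\otimes d}$, so its coinvariants vanish. The result now
follows since $H_0(H;-)$ is right exact.
\end{proof}

\bigskip

\begin{thebibliography}{FFSS}

\bibitem[Ad]{Ad} A. Adem, Recent developments in the cohomology of finite
groups, Notices Amer. Math. Soc. 44 (1997), 806--812

\bibitem[BDH]{BDH} G. Baumslag, E. Dyer, \& A. Heller, The topology of discrete
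groups, J. Pure Appl. Algebra 16 (1980), 1--47

\bibitem[Be]{Be} S. Betley, Homology of $Gl(R)$ with coefficients in a functor
of finite degree, J. Algebra 150 (1992), 73--86

\bibitem[BK]{BK} A. K. Bousfield \& D. M. Kan, Homotopy limits, completions and
localizations, Lecture Notes in Math. 304, Springer-Verlag (1972)

\bibitem[BLO]{BLO} C. Broto, R. Levi, \& B. Oliver, An algebraic model for
finite loop spaces, Algebr. Geom. Topol. 14 (2014), 2915--2981;
arXiv:1212.2033

\bibitem[DE]{DE} M. Dutour Sikiri\'c \& G. Ellis, Wythoff polytopes and
low-dimensional homology of Mathieu groups, J. Algebra 322 (2009), 4143--4150

\bibitem[EM]{EM} S. Eilenberg \& S. Mac\,Lane, On the groups $H(\Pi,n)$, II,
Ann. of Math. 60 (1954), 49--139

\bibitem[FFSS]{FFSS} V. Franjou, E. Friedlander, A. Scorichenko, \& A. Suslin,
General linear and functor cohomology over finite fields, Ann. of Math. 150
(1999), 663--728

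\bibitem[GJ]{GJ} P. Goerss \& J. F. Jardine, Simplicial homotopy theory,
Birkh\"auser (1999)

\bibitem[KT]{KT} D. M. Kan \& W. P. Thurston, Every connected space has the
homology of a $K(\pi,1)$, Topology 15 (1976), 253--258

\bibitem[Ma]{Ma} J. P. May, Simplicial objects in algebraic topology, Van
Nostrand (1967)

\bibitem[Mi]{Mi} R. J. Milgram, The cohomology of the Mathieu group $M_{23}$,
J. Group Theory 3 (2000), 7--26

\bibitem[Q]{Q} D. Quillen, On the cohomology and $K$-theory of the general
linear groups over a finite field, Ann. of Math. 96 (1972), 552--586

\bibitem[Ro]{Ro} C. A. Robinson, Moore--Postnikov systems for non-simple
fibrations, Illinois J. Math. 16 (1972), 234--242

\bibitem[Sw]{Sw} R. G. Swan, The nontriviality of the restriction map in the
cohomology of groups, Proc. Amer. Math. Soc. 11 (1960), 885--887

\end{thebibliography}

\end{document}
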